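\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
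\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hor}{\mathsf{H}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\ext}[1]{{\textstyle\bigwedge}^{#1}}
\newcommand{\dual}{^{\vee}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Vector bundles of rank three on $\PP^5$ and the Horrocks transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, the known indecomposable vector bundles of rank 3 on $\PP^5$ are pullbacks of a single bundle found by Horrocks in 1978. We turn his construction into an operation on rank 3 bundles, iterate it, and show that it is \'etale on moduli. This produces open families of stable bundles whose second cohomology modules need arbitrarily many generators. In particular, no finite list of bundles accounts for all rank 3 bundles on $\PP^5$ by pullback and specialization.
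\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero. Finding indecomposable vector bundles of rank at most $n-2$ on $\PP^n$, for $n\ge4$, is a long-standing problem; see Hartshorne~\cite{Ha}, Okonek--Schneider--Spindler~\cite{OSS}, and Fl{\o}ystad~\cite[\S7]{Fl}. The known sources are the Horrocks--Mumford bundle~\cite{HM}, of rank 2 on $\PP^4$, and the \textsl{parent bundle} $\sB$ of Horrocks~\cite{Ho78}, of rank 3 on $\PP^5$.

One bundle gives rise to many. Six forms of positive, possibly unequal, degrees with no common zero on $\PP^5$ define a finite morphism $g:\Aff^6\to\Aff^6$. We call a bundle $\sE$ on $\PP^5$ a \textsl{pullback} of a bundle $\sG$ on $\Aff^6\smallsetminus0$ if, for some such $g$, the inverse image of $\sE$ on $\Aff^6\smallsetminus0$ is isomorphic to $g^*\sG$. The pullbacks of $\sB$ include its twists, its inverse images under endomorphisms of $\PP^5$, and the weighted \textsl{relation bundles} of Horrocks, studied in depth by Ancona--Ottaviani~\cite{AO}. To our knowledge, all indecomposable rank 3 bundles on $\PP^5$ described so far over $k$ are of this kind. In positive characteristic there are other constructions, see Kumar--Peterson--Rao~\cite{KPR}.

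We show that there are many more. Let $\mu(\sE)$ be the minimal number of generators of the module $H^2_*(\sE)=\bigoplus_tH^2(\PP^5,\sE(t))$. This number is unchanged by pullback (see Lemma~\ref{lem:pullback}), and $\mu(\sB)=1$. Let $M(c)$ be the moduli space of slope stable rank 3 bundles on $\PP^5$ with Chern classes $(c_1,c_2,c_3)=(0,c,0)$. Our main result (see Theorem~\ref{thm:main} and Corollary~\ref{cor:finite}) is the following.

\begin{thm1}
For every $n\ge1$, some $M(c)$ has a nonempty Zariski open subset on which $\mu\ge2^n-1$. Hence, given any finite set of vector bundles on $\Aff^6\smallsetminus0$, there is a stable rank 3 bundle on $\PP^5$ that is neither a pullback of one of them nor a limit of such pullbacks.
\end{thm1}

The parent bundle is built from the quadratic form on the second exterior power of a rank 4 bundle, and it has $\SL_3$ as a group of symmetries. It can therefore be twisted by any rank 3 bundle $\sF$ with trivial determinant. A nowhere vanishing section $z$ of $(\sF\oplus\sF\dual)(d)$ then yields a new rank 3 bundle $\Hor(\sF,z)$, the \textsl{Horrocks transform} (see \S\ref{sec:transform}). When $\sF$ is a sum of line bundles, this is a relation bundle. But $\Hor(\sF,z)$ again has rank 3 and trivial determinant, so it can serve as the next $\sF$. Theorem~1 follows by induction from the properties of this operation (see Propositions~\ref{prop:stable} and~\ref{prop:generators} and Theorem~\ref{thm:etale}).

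\begin{thm2}
Let $\sF$ be any rank 3 bundle on $\PP^5$ with $c_1(\sF)=0$. For $d\gg0$ and general $z$, the bundle $\sE=\Hor(\sF,z)$ is stable, has Chern classes $(0,\,4c_2(\sF)+3d^2,\,0)$, and satisfies
$$
\mu(\sE)=\mu(\sE\dual)\ge\mu(\sF)+\mu(\sF\dual)+1 .
$$
Moreover, the morphism of moduli stacks $\Hor$ is \'etale at $(\sF,z)$. In particular, every small deformation of $\sE$ is the Horrocks transform of a small deformation of $(\sF,z)$.
\end{thm2}

The monad of \S\ref{sec:transform} is, for split $\sF$, that of Horrocks~\cite{Ho78}. The symmetries of $\sB$ are studied there and by Decker--Manolache--Schreyer~\cite{DMS}, and the deformations of $\sB$ and of the relation bundles are studied in \cite{DMS} and \cite{AO}. The facts about $\sB$ in \S\ref{subsec:parent} overlap with this work; we prove them because we need a precise form. The idea of feeding nonsplit bundles back into a monad appears, for rank 2 bundles on $\PP^3$, in Horrocks~\cite{Ho68}. What is new here is the iteration on $\PP^5$ and the control of cohomology and deformations along it.

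The results of \S\ref{sec:transform} and \S\ref{sec:P5} only require 2 to be invertible. Characteristic zero is used in \S\ref{sec:deformations}, through Bott's theorem and linear reductivity.

\section{The Horrocks transform}
\label{sec:transform}

Let $X$ be a scheme with 2 invertible. For a vector bundle $\sF$ on $X$, we give $\sP=\sF\oplus\sF\dual$ the symplectic form
$$
\omega\bigl((u,\alpha),(v,\beta)\bigr)=\beta(u)-\alpha(v).
$$

\begin{definition}
A \textsl{Horrocks datum} on $X$ consists of a rank 3 bundle $\sF$ with a generator $\psi_1$ of $\det\sF$, a line bundle $\sL$, and a nowhere vanishing section $z=(x,\xi)$ of $\sP\otimes\sL$. We denote it by $(\sF,z)$.
\end{definition}

Fix such a datum. Let $\psi_2$ be the generator of $\det\sF\dual$ dual to $\psi_1$, and put $\vol=\psi_1\wedge\psi_2$.

\subsection{Some linear algebra}

Let $\iota_z:\ext{j}\sP\to\ext{j-1}\sP\otimes\sL$ be contraction with $\omega(z,-)$. It is an antiderivation of square zero. Define bundles $\sK$ and $\sN$, of ranks 5 and 4, by
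\begin{equation}
\label{eq:KN}
0\to\sK\to\sP\xrightarrow{\iota_z}\sL\to0,
\qquad
0\to\sL^{-1}\xrightarrow{z}\sK\to\sN\to0 .
\end{equation}
The standard filtrations of exterior powers (see, e.g., Auel~\cite[\S2]{Au}) give exact sequences
\begin{gather}
\label{eq:wedgeK}
0\to\ext2\sK\to\ext2\sP\xrightarrow{\iota_z}\sK\otimes\sL\to0,\\
\label{eq:wedgeN}
0\to\sN\otimes\sL^{-1}\to\ext2\sK\to\ext2\sN\to0 .
\end{gather}

The form $\omega$ descends to a symplectic form on $\sN$. The wedge product gives a nondegenerate symmetric form $\langle-,-\rangle$ on $\ext2\sN$. We normalize it by
$$
z\wedge\alpha\wedge\beta=\langle\bar\alpha,\bar\beta\rangle\,\iota_z\vol
$$
for local sections $\alpha,\beta$ of $\ext2\sK$ with images $\bar\alpha,\bar\beta$. Let $\sQ$ be the kernel of $\omega:\ext2\sN\to\sO_X$. It is the orthogonal complement of the bivector dual to $\omega$, whose norm is a unit because 2 is invertible. Thus $\ext2\sN\cong\sQ\oplus\sO_X$, and $\sQ$ is a rank 5 bundle on which $\langle-,-\rangle$ is nondegenerate.

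If $\psi$ is a section of $\ext3\sP$, then $\iota_z\psi$ is killed by $\iota_z$, so it is a section of $\ext2\sK\otimes\sL$. Let $s(\psi)$ be its image in $\ext2\sN\otimes\sL$. We have
\begin{equation}
\label{eq:pairing}
\langle s(\psi),s(\psi')\rangle\,\vol=-\,z\wedge\psi\wedge\iota_z\psi' ,
\end{equation}
since $\iota_z$ is injective on $\det\sP$ and sends both sides to $z\wedge\iota_z\psi\wedge\iota_z\psi'$.

\begin{lemma}
\label{lem:lagrangian}
Let $\sG\subset\sP$ be a lagrangian subbundle and $\psi$ a generator of $\det\sG$. Then $s(\psi)$ is a section of $\sQ\otimes\sL$ with $\langle s(\psi),s(\psi)\rangle=0$. It vanishes exactly at the points where $z$ lies in $\sG$. At any other point, $\sG\cap\sK$ is a plane that injects into $\sN$, and $s(\psi)$ spans the second exterior power of its image.
\end{lemma}

\begin{proof}
The bivector $\iota_z\psi$ lies in $\ext2\sG\otimes\sL$. It is killed by $\omega$ because $\sG$ is isotropic, and its square is zero because $\ext4\sG=0$. This gives the first claim. Now work at a point. If $z\in\sG=\sG^\perp$, then $\iota_z\psi=0$. Otherwise $\omega(z,-)$ is nonzero on $\sG$, its kernel $\sG\cap\sK$ is a plane not containing $z$, and $\iota_z\psi$ generates the determinant of this plane.
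\end{proof}

We apply this to $\sF$ and $\sF\dual$. Put
$$
s_1=s(\psi_1),\qquad s_2=s(\psi_2),\qquad\sigma=s_1+s_2,\qquad\sigma'=s_1-s_2 .
$$

\begin{proposition}
\label{prop:monad}
The sections $\sigma$ and $\sigma'$ vanish nowhere, and $\langle\sigma,\sigma'\rangle=0$. Hence
\begin{equation}
\label{eq:monad}
\sL^{-1}\xrightarrow{\ \sigma\ }\sQ\xrightarrow{\langle\sigma',-\rangle}\sL
\end{equation}
is a monad, whose cohomology is a vector bundle of rank 3.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:lagrangian}, we have $\langle\sigma,\sigma'\rangle=\langle s_1,s_1\rangle-\langle s_2,s_2\rangle=0$. Also $s_1$ vanishes exactly where $\xi=0$, and $s_2$ exactly where $x=0$, so they have no common zero.

It remains to see that $s_1$ and $s_2$ are independent at a point where $x$ and $\xi$ are both nonzero. If not, the planes $\ker\xi\subset\sF$ and $\ker x\subset\sF\dual$ have the same image in $\sN$. Then $\ker\xi$ is contained in the span of $\sF\dual$ and $z$. Projecting to $\sF$ puts the plane $\ker\xi$ inside the line spanned by $x$, which is absurd.
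\end{proof}

\begin{definition}
The \textsl{Horrocks transform} $\Hor(\sF,z)$ is the cohomology of \eqref{eq:monad}.
\end{definition}

The dual of $\Hor(\sF,z)$ is the cohomology of the monad obtained by exchanging $\sigma$ and $\sigma'$.

\subsection{Torsorial interpretation}
\label{subsec:torsor}

Suppose that $X$ is a scheme over a field $k$ of characteristic $\ne2$. Let $V=k^3$ and $W=V\oplus V\dual$, and let $P\cong\PP^5$ be the space of lines in $W$. The trivial bundle $V\otimes\sO_P$ and the tautological section of $W\otimes\sO_P(1)$ form a Horrocks datum on $P$. Its transform is the parent bundle $\sB$. The datum is invariant under $\SL(V)$, so $\sB$ is $\SL(V)$-equivariant. Its determinant is equivariantly trivial, since it has degree zero and $\SL(V)$ has no nontrivial characters. We fix a trivialization, and so obtain a morphism of stacks
$$
h:[P/\SL(V)]\to B\SL_3 .
$$

A morphism $\varphi:X\to[P/\SL(V)]$ is the same as a rank 3 bundle $\sF$ with trivialized determinant and a line subbundle $\sL^{-1}\subset\sP$, that is, a Horrocks datum. The construction above commutes with base change, so
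$$
\Hor(\sF,z)=\varphi^*\sB .
$$
If $U$ is a representation of $\SL(V)$, then $\varphi^*(U\otimes\sO_P(j))=U(\sF)\otimes\sL^{j}$, where $U(\sF)$ is the bundle associated to $\sF$ and $U$.

\section{The transform on $\PP^5$}
\label{sec:P5}

In this section $k$ is algebraically closed of characteristic $\ne2$, and $X=\PP^5$. Let $R$ be the homogeneous coordinate ring, with irrelevant ideal $\fm$. We take $\sL=\sO(d)$ with $d>0$. We will often use that line bundles on $X$ have no cohomology in degrees $1,\dots,4$.

\subsection{Chern classes and stability}

Since $\det\sF$ is trivial, we have
\begin{equation}
\label{eq:wedgeP}
\ext2\sP\cong\sF\dual\oplus(\sF\otimes\sF\dual)\oplus\sF .
\end{equation}
For an integer $b\ge5$, call $\sF$ \textsl{$b$-bounded} if $\ext2\sP$ is $(b-5)$-regular in the sense of Castelnuovo--Mumford. This is an open condition on $\sF$, and it holds for $b\gg0$. The bundles $\sG=\sP$ and $\sG=\ext2\sP$ are then self-dual and $(b-5)$-regular. So $\sG(t)$ is globally generated for $t\ge b$, and by Serre duality
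\begin{equation}
\label{eq:bounded}
H^i(\sG(t))=0\quad\text{if }i\ge1\text{ and }t\ge b,\quad\text{or if }i\le4\text{ and }t\le-b .
\end{equation}
For $d\ge b$, a general section $z$ of $\sP(d)$ vanishes nowhere, because the rank 6 exceeds $\dim X$. From \eqref{eq:KN} and \eqref{eq:bounded} we get, for $d\ge b$,
\begin{gather}
\label{eq:H23}
H^i_*(\sN)\cong H^i_*(\sK)\cong H^i_*(\sP)\qquad(i=2,3),\\
\label{eq:H1}
H^1(\sN(t))\cong H^1(\sK(t))\cong
\begin{cases}k&\text{if }t=-d,\\0&\text{if }t<-d.\end{cases}
\end{gather}

\begin{proposition}
\label{prop:stable}
The bundle $\sE=\Hor(\sF,z)$ has Chern classes $(0,\,4c_2(\sF)+3d^2,\,0)$. If $\sF$ is $b$-bounded, $d\ge b$, and $\dim R_{d-b}\ge h^0(\ext2\sP)$, then $\sE$ is slope stable for general $z$.
\end{proposition}

\begin{proof}
Both $\sE$ and $\sE\dual$ have class $[\sQ]-[\sO(d)]-[\sO(-d)]$ in $K_0(X)$. Thus $\ch_1(\sE)$ and $\ch_3(\sE)$ vanish, and $c_1(\sE)=c_3(\sE)=0$. We have $\ch_2(\sN)=-2c_2(\sF)-d^2$. As $\sN$ has rank 4 and $c_1(\sN)=0$, we have $\ch_2(\sQ)=\ch_2(\ext2\sN)=2\ch_2(\sN)$. Therefore
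$$
c_2(\sE)=-\ch_2(\sE)=-2\ch_2(\sN)+d^2=4c_2(\sF)+3d^2 .
$$

Let $\alpha$ be a nonzero section of $\ext2\sP$. As $\sP(b)$ is globally generated, it has a section $z_0$ with $\iota_{z_0}\alpha\ne0$. The linear map $z\mapsto\iota_z\alpha$ on $H^0(\sP(d))$ is injective on $R_{d-b}\,z_0$, so its kernel has codimension at least $h^0(\ext2\sP)$. The lines $k\alpha$ form a projective space of smaller dimension than this. Hence a general $z$ satisfies $\iota_z\alpha\ne0$ for every $\alpha\ne0$.

For such $z$, we have $H^0(\ext2\sK)=0$ by \eqref{eq:wedgeK}. By \eqref{eq:wedgeN} and \eqref{eq:H1}, it follows that $h^0(\ext2\sN)\le h^1(\sN(-d))=1$. Since $\ext2\sN\cong\sQ\oplus\sO$, we conclude that $H^0(\sQ)=0$. The monad \eqref{eq:monad} and its dual embed $H^0(\sE)$ and $H^0(\sE\dual)$ in $H^0(\sQ)$. Finally, a rank 3 bundle with $c_1=0$ is stable if neither it nor its dual has a nonzero section, see \cite[Ch.~II, \S1.2]{OSS}.
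\end{proof}

\subsection{The second cohomology module}

Recall that $\mu(\sE)=\dim_kH^2_*(\sE)/\fm H^2_*(\sE)$.

\begin{lemma}
\label{lem:pullback}
Let $\sG$ be a vector bundle on $\Aff^6\smallsetminus0$. Then $\mu$ takes the same value on all pullbacks of $\sG$.
\end{lemma}

\begin{proof}
Let $D=H^2(\Aff^6\smallsetminus0,\sG)$, and let $\sE$ be a pullback of $\sG$ by $g$. The morphism $g$ is finite and flat, and $g^{-1}(0)=\{0\}$ as a set. By flat base change,
$$
H^2_*(\sE)\cong H^2(\Aff^6\smallsetminus0,g^*\sG)\cong D\otimes_{R,g}R .
$$
Reducing modulo $\fm$ gives $\mu(\sE)=\dim_kD/\fm D$.
\end{proof}

\begin{proposition}
\label{prop:generators}
Let $\sF$ be $b$-bounded and $d\ge2b$. For every nowhere vanishing $z$, the bundle $\sE=\Hor(\sF,z)$ satisfies
$$
\mu(\sE)=\mu(\sE\dual)\ge\mu(\sF)+\mu(\sF\dual)+1 .
$$
\end{proposition}

\begin{proof}
The monad \eqref{eq:monad} and its dual identify both $H^2_*(\sE)$ and $H^2_*(\sE\dual)$ with $H^2_*(\sQ)=H^2_*(\ext2\sN)$. Put
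$$
D=H^2_*(\ext2\sN),\qquad D'=H^2_*(\ext2\sK),\qquad D''=H^2_*(\ext2\sP).
$$
By \eqref{eq:bounded}, the module $D''$ is concentrated in degrees $-b<t<b$.

By \eqref{eq:H23} and \eqref{eq:bounded}, the groups $H^2(\sN(t-d))$ and $H^3(\sN(t-d))$ vanish for $t\le b$. So \eqref{eq:wedgeN} shows that $D'\to D$ is bijective in degrees $t\le b$. The same is then true of $D'/\fm D'\to D/\fm D$. It therefore suffices to count generators of $D'$ in degrees at most $b$.

From \eqref{eq:wedgeK} we have an exact sequence
$$
H^1(\ext2\sP(t))\to H^1(\sK(t+d))\to D'_t\to D''_t\to H^2(\sK(t+d)).
$$
The last group vanishes for $t\ge-b$, so $D'\to D''$ is surjective. Hence $D'$ has at least $\mu(\ext2\sP)$ minimal generators in degrees $-b<t<b$. For $t\le-b$, the sequence gives $D'_t\cong H^1(\sK(t+d))$. By \eqref{eq:H1}, this is $k$ for $t=-2d$ and zero for $t<-2d$. So $D'$ has a further minimal generator in degree $-2d$. We conclude by \eqref{eq:wedgeP}, which gives $\mu(\ext2\sP)\ge\mu(\sF)+\mu(\sF\dual)$.
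\end{proof}

\begin{remark}
Start from $\sO^3$ and apply Propositions~\ref{prop:stable} and~\ref{prop:generators} $n$ times. In any characteristic $\ne2$, this already gives a stable rank 3 bundle on $\PP^5$ with $\mu\ge2^n-1$. The next section shows that, in characteristic zero, the extra generators cannot be deformed away.
\end{remark}

\section{Deformations}
\label{sec:deformations}

From now on, $k$ is algebraically closed of characteristic zero. We first compute the deformations of the parent bundle and then transfer the result to every Horrocks transform of large degree.

\subsection{The parent bundle}
\label{subsec:parent}

In this subsection, $\sN$ and $\sQ$ are the bundles on $P$ attached to the tautological datum, and $S$ is the homogeneous coordinate ring of $P$. We write $z=\sum x_ie_i+\sum\xi_ie^i$ for dual bases $e_i$ of $V$ and $e^i$ of $V\dual$, and we put $q=\sum x_i\xi_i$.

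The bundle $\sN$ is homogeneous under $\Sp(W)$. For $\lambda=(\lambda_1\ge\lambda_2\ge0)$, let $\sN_\lambda$ be the bundle associated to $\sN$ by the irreducible representation of $\Sp_4$ of highest weight $\lambda$. Then
$$
\sQ=\sN_{1,1},\qquad\ext2\sQ=\sN_{2,0},\qquad S^2\sQ=\sO\oplus\sN_{2,2}.
$$
Bott's theorem~\cite{Bo} takes the following form. Put $a=t+3$, $l=\lambda_1+2$, and $m=\lambda_2+1$. If $a\in\{0,\pm l,\pm m\}$, then $\sN_\lambda(t)$ has no cohomology. Otherwise its cohomology lies in the single degree $0,1,\dots,5$ according as $a$ lies in
$$
(l,\infty),\quad(m,l),\quad(0,m),\quad(-m,0),\quad(-l,-m),\quad(-\infty,-l).
$$
In that degree it is the irreducible $\Sp(W)$-module whose highest weight is obtained by sorting $|a|,l,m$ decreasingly and subtracting $(3,2,1)$. We record what we need.
\begin{enumerate}
\item[(B1)] $H^0(\sQ(t))=0$ for $t\le0$, and $H^0(\sQ(1))$ is the module of highest weight $(1,1,1)$, of dimension 14. Also $H^1_*(\sQ)=0$, and $H^2_*(\sQ)$ is one-dimensional, in degree $-2$.
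\item[(B2)] $h^0(\sQ\otimes\sQ)=1$. The dimension of $H^1(\sQ\otimes\sQ(t))$ is 6 for $t=-1$, is 14 for $t=0$, and is zero otherwise.
\item[(B3)] $H^2(\sQ\otimes\sQ(-1))=H^2(S^2\sQ(-1))$ has dimension 14.
\item[(B4)] $H^3(\sN_\lambda(t))=0$ for all $\lambda$ when $t\ge-3$.
\end{enumerate}
By (B1), $\mu(\sB)=1$, and neither $\sB$ nor $\sB\dual$ has a nonzero section. So $\sB$ is stable, hence simple.

\begin{lemma}
\label{lem:quadrics}
The space $J=\langle\sigma',H^0(\sQ(1))\rangle\subset S_2$ has dimension 13. It is spanned by $q$ and the monomials $x_ix_j$ and $\xi_i\xi_j$.
\end{lemma}

\begin{proof}
The trivectors $\psi_1$, $e_1\wedge e^2\wedge e^3$, and $e^1\wedge e_2\wedge e_3$ span lagrangians of $W$. By Lemma~\ref{lem:lagrangian}, they give sections of $\sQ(1)$. By \eqref{eq:pairing}, their pairings with $\sigma'$ are $\pm q$, $\pm\xi_1^2$, and $\pm x_1^2$, respectively. As $J$ is stable under $\SL(V)$, it contains the stated 13-dimensional space. On the other hand, $h^0(\sQ(1))=14$ and $\langle\sigma',\sigma\rangle=0$.
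\end{proof}

\begin{lemma}
\label{lem:h1}
We have $H^1(\End\sB(t))=0$ for $t\le-2$. Moreover, $h^1(\End\sB(-1))\le6$ and $h^1(\End\sB)\le27$.
\end{lemma}

\begin{proof}
Tensoring \eqref{eq:monad} with its dual shows that $\End\sB$ is quasi-isomorphic to a complex
$$
\sO(-2)\to\sQ(-1)^{2}\to(\sQ\otimes\sQ)\oplus\sO^{2}\to\sQ(1)^{2}\to\sO(2),
$$
in degrees $-2,\dots,2$. Twist by $\sO(t)$ and consider the hypercohomology spectral sequence. The terms of total degree 1 that can be nonzero are
$$
E_1^{-1,2}=H^2(\sQ(t-1))^2,\qquad E_1^{0,1}=H^1(\sQ\otimes\sQ(t)),\qquad E_1^{1,0}=H^0(\sQ(t+1))^2 .
$$
For $t\le-2$ they all vanish, by (B1) and (B2).

For $t=-1$ their dimensions are $2$, $6$, and $0$. So it suffices to show that $d_1$ is injective on $E_1^{-1,2}$. Consider the multiplication map
$$
\nu:H^0(\sQ(1))\otimes H^2(\sQ(-2))\to H^2(\sQ\otimes\sQ(-1)).
$$
The evaluation map $H^0(\sQ(1))\otimes\sO\to\sQ(1)$ is surjective by homogeneity. Its source is $(\ext3W/W)\otimes\sO$. Using the filtration of $W\otimes\sO$ with quotients $\sO(-1)$, $\sN$, $\sO(1)$, we see that the kernel $\sM$ of evaluation has a filtration with quotients $\sQ(-1)$ and $\sN$. By (B4), $H^3(\sM\otimes\sQ(-2))=0$. Hence $\nu$ is surjective, and it is bijective by (B1) and (B3).

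Let $\eta$ span $H^2(\sQ(-2))$. By (B3), exchanging the two factors of $\sQ\otimes\sQ$ acts trivially on the target of $\nu$. So the image of $d_1$ is spanned by $\nu(\sigma\otimes\eta)$ and $\nu(\sigma'\otimes\eta)$. These are independent, as required.

For $t=0$ the three dimensions are $0$, $14$, and $28$. The relevant part of the bottom row is
$$
k^3\to H^0(\sQ(1))^2\to S_2 .
$$
The kernel of the first map survives to $H^0(\End\sB)=k$, so this map has rank at least 2. The image of the second map contains $J$, so its rank is at least 13. Thus $h^1(\End\sB)\le14+(28-2-13)=27$.
\end{proof}

\begin{lemma}
\label{lem:stabilizer}
The stabilizer of the isomorphism class of $\sB$ in $\PGL(W)$ has Lie algebra $\fsl(V)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the identity component of the stabilizer. It contains the image of $\SL(V)$. Since $H^1_*(\sQ)=0$, the monad shows that $H^1_*(\sB)$ is a cyclic $S$-module whose annihilator has degree 2 part $J$. So $\Gamma$ preserves $J$.

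By Lemma~\ref{lem:quadrics}, the square of a linear form lies in $J$ if and only if the form involves only the $x_i$ or only the $\xi_i$. Being connected, $\Gamma$ preserves each of $V$ and $V\dual$. It then preserves the line $kq$, which is the part of $J$ of bidegree $(1,1)$. It follows that $\Gamma$ lies in the image of $\GL(V)$, acting on $V\oplus V\dual$.

If $\Gamma$ were larger than the image of $\SL(V)$, it would contain the symplectic transformations $\tau_u=(u,u^{-1})$ for all $u\in k^\times$. Now $\tau_u$ carries the monad \eqref{eq:monad} to the one defined by $u^3s_1\pm u^{-3}s_2$. The groups $H^i(\sQ(-1))$ for $i=0,1$ and $H^i(\sO(-2))$ for $i=1,2$ vanish. Under these conditions, an isomorphism between the cohomology bundles of the two monads lifts to an isomorphism of monads, see \cite[Ch.~II, Lemma~4.1.3]{OSS}. As $\sQ$ is simple by (B2), the section $u^3s_1+u^{-3}s_2$ would be proportional to $s_1+s_2$. This forces $u^6=1$, a contradiction.
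\end{proof}

Let $\sA$ be the Atiyah bundle of the $\SL_3$-torsor of frames of $\sB$. It is $\SL(V)$-equivariant and sits in an exact sequence
\begin{equation}
\label{eq:atiyah}
0\to\End_0\sB\to\sA\to T_P\to0,
\end{equation}
where $\End_0$ denotes endomorphisms of trace zero. The action of $\SL(V)$ on frames gives a map $\fsl(V)\to H^0(\sA)$.

\begin{proposition}
\label{prop:atiyah}
The map $\fsl(V)\to H^0(\sA)$ is bijective. Moreover, $H^0(\sA(t))=0$ for $t<0$, and $H^1(\sA(t))=0$ for $t\le0$.
\end{proposition}

\begin{proof}
For $t\le0$ we have $H^0(\End_0\sB(t))=0$ and $H^1(T_P(t))=0$. So $H^0(\sA(t))$ and $H^1(\sA(t))$ are the kernel and cokernel of the connecting map
$$
\delta_t:H^0(T_P(t))\to H^1(\End_0\sB(t))=H^1(\End\sB(t)).
$$
For $t\le-2$, both sides vanish by Lemma~\ref{lem:h1}.

The map $\delta_0$, defined on $H^0(T_P)=\fsl(W)$, is the differential of the orbit map from $\PGL(W)$ to the moduli space at $\sB$. In characteristic zero its kernel is the Lie algebra of the stabilizer, which is $\fsl(V)$ by Lemma~\ref{lem:stabilizer}. Its rank is therefore $35-8=27$, and it is surjective by Lemma~\ref{lem:h1}.

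Finally, suppose that $\delta_{-1}$ kills a nonzero $v\in W=H^0(T_P(-1))$. Choose a nonzero linear form $\ell$ with $\ell(v)=0$. Then $\delta_0$ kills $\ell v$, which is an endomorphism of $W$ of rank one. But the elements of $\fsl(V)$ act on $W$ with even rank. So $\delta_{-1}$ is injective, and it is bijective by Lemma~\ref{lem:h1}.
\end{proof}

\subsection{The transform is \'etale}

We return to $X=\PP^5$. Let $\fM$ be the stack of rank 3 bundles on $X$ with trivialized determinant. Let $\fN_d$ be the stack of such bundles $\sF$ together with a line subbundle of $\sP$ of degree $-d$. Both are algebraic and locally of finite type over $k$. Composition with the morphism $h$ of \S\ref{subsec:torsor} defines
$$
\Hor:\fN_d\to\fM .
$$
The morphism $h$ is smooth, its fiber being the quotient of the frame bundle of $\sB$ by $\SL(V)$. Its relative tangent complex is
$$
\sT=[\,\fsl(V)\otimes\sO_P\to\sA\,],
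$$
in degrees $-1$ and $0$.

\begin{theorem}
\label{thm:etale}
For every $\sF$ in $\fM$ there is an integer $d_0$ with the following property. For all $d\ge d_0$ and all nowhere vanishing $z\in H^0(\sP(d))$, the morphism $\Hor:\fN_d\to\fM$ is \'etale at $(\sF,z)$.
\end{theorem}

\begin{proof}
Call an equivariant bundle on $P$ \textsl{negative} if it is a finite sum of bundles $U\otimes\sO_P(-j)$, with $U$ a representation of $\SL(V)$ and $j\ge1$. We first resolve $\sT$ by negative bundles.

By Proposition~\ref{prop:atiyah}, the finite length module $H^1_*(\sA)$ lives in positive degrees. So $\sC=\bigoplus_jH^1(\sA(j))\otimes\sO_P(-j)$ is negative. Form the universal extension
$$
0\to\sA\to\sA'\to\sC\to0 .
$$
Its class is invariant, so it can be made equivariant because $\SL(V)$ is linearly reductive. By construction $H^1_*(\sA')=0$. Hence the $S$-module $H^0_*(\sA')$ has depth at least 3 and projective dimension at most 3.

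In degrees $\le0$ this module agrees with $H^0_*(\sA)$. So it vanishes in negative degrees and equals $\fsl(V)$ in degree zero. Sheafifying an equivariant minimal free resolution gives an exact sequence
$$
0\to\sC_3\to\sC_2\to\sC_1\to\sC_0\oplus(\fsl(V)\otimes\sO_P)\to\sA'\to0
$$
with all $\sC_i$ negative. Thus $\sT'=[\,\fsl(V)\otimes\sO_P\to\sA'\,]$ is quasi-isomorphic to $[\sC_3\to\sC_2\to\sC_1\to\sC_0]$, in degrees $-3,\dots,0$. There is also an exact triangle $\sT\to\sT'\to\sC$.

Let $\varphi:X\to[P/\SL(V)]$ correspond to $(\sF,z)$. The bundles $\varphi^*\sC$ and $\varphi^*\sC_i$ are sums of bundles $U(\sF)(-jd)$, where $(U,j)$ runs over a fixed finite set and $j\ge1$. By Serre duality and Serre vanishing, there is a $d_0$, depending only on $\sF$, such that for $d\ge d_0$ they have cohomology only in degree 5. Then $\HH^i(X,\varphi^*\sT')=0$ for $i<5-3=2$. The triangle now gives
\begin{equation}
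\label{eq:vanishing}
\HH^i(X,\varphi^*\sT)=0\qquad\text{for }i\le1 .
\end{equation}

We conclude by the infinitesimal criterion. Let $A'\to A$ be a surjection of artinian local $k$-algebras with kernel of length one. Suppose we are given a deformation $\varphi_A$ of $\varphi$ over $A$, and an extension of $h\circ\varphi_A$ to a morphism $X_{A'}\to B\SL_3$. Base changing $h$ along this morphism gives a smooth algebraic stack over $X_{A'}$, and $\varphi_A$ is a section of it over $X_A$. The obstruction to extending this section to $X_{A'}$ lies in $\HH^1(X,\varphi^*\sT)$. When it vanishes, the isomorphism classes of extensions form a torsor under $\HH^0(X,\varphi^*\sT)$, and each has automorphism group $\HH^{-1}(X,\varphi^*\sT)$; see Olsson~\cite[Thm.~1.5]{Ol}. By \eqref{eq:vanishing}, an extension exists and is unique up to unique isomorphism.
\end{proof}

Together with Propositions~\ref{prop:stable} and~\ref{prop:generators}, this proves Theorem~2.

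\subsection{New components of the moduli space}

The locus in $\fM$ of stable bundles with Chern classes $(0,c,0)$ is open, and it is a gerbe over $M(c)$ banded by the cube roots of unity. So the two have the same open subsets and the same local geometry.

\begin{theorem}
\label{thm:main}
For every $n\ge1$ there are an integer $c$ and a nonempty open subset of $M(c)$ whose members $\sE$ all satisfy $\mu(\sE)\ge2^n-1$ and $\mu(\sE\dual)\ge2^n-1$.
\end{theorem}

\begin{proof}
We construct nonempty open substacks $\fU_n\subset\fM$ on which both inequalities hold, starting with $\fU_0=\fM$. Given $\fU_n$, choose a point $\sF$ of it and an integer $b$ such that $\sF$ is $b$-bounded. Choose $d\ge2b$ so large that Proposition~\ref{prop:stable} and Theorem~\ref{thm:etale} apply to $\sF$.

Let $\fN'\subset\fN_d$ consist of the pairs $(\sF',z')$ such that:
\begin{enumerate}
\item $\sF'$ lies in $\fU_n$, is $b$-bounded, and has $c_2(\sF')=c_2(\sF)$;
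\item $\Hor(\sF',z')$ is stable;
\item $\Hor$ is \'etale at $(\sF',z')$.
\end{enumerate}
These conditions are open, and $(\sF,z)$ satisfies them for general $z$. As \'etale morphisms are open, $\fU_{n+1}=\Hor(\fN')$ is a nonempty open substack of $\fM$. Its members are stable with Chern classes $(0,\,4c_2(\sF)+3d^2,\,0)$. By Proposition~\ref{prop:generators}, they and their duals have $\mu\ge2(2^n-1)+1=2^{n+1}-1$.
\end{proof}

\begin{corollary}
\label{cor:finite}
Let $\sG_1,\dots,\sG_r$ be vector bundles on $\Aff^6\smallsetminus0$. Then some $M(c)$ has a nonempty open subset containing no pullback of any $\sG_i$. No point of this subset lies in the closure of the set of such pullbacks.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:pullback}, $\mu$ is bounded on these pullbacks. Apply Theorem~\ref{thm:main} with $n$ large.
\end{proof}

This completes the proof of Theorem~1. For the parent bundle alone, two steps suffice. Indeed, for $d\gg0$ and general $z$, the bundle $\Hor(\sB,z)$ lies in $M(3d^2+12)$. It has $\mu\ge3$, and so do all nearby bundles, because the small deformations of $\sB$ are its translates under $\PGL(W)$ (see the proof of Proposition~\ref{prop:atiyah}).

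The transform also carries the local geometry of the moduli stack at any bundle, stable or not, into the stable locus.

\begin{corollary}
Let $\sF$ be a rank 3 bundle on $\PP^5$ with $c_1(\sF)=0$. For $d\gg0$ and general $z$, the space $M(4c_2(\sF)+3d^2)$ at $\Hor(\sF,z)$ and the stack $\fM$ at $\sF$ have the same singularity up to smooth morphisms. The former has local dimension
$$
\dim_{\sF}\fM+h^0(\sF(d))+h^0(\sF\dual(d))-1 .
$$
\end{corollary}

\begin{proof}
Over the $b$-bounded locus of $\fM$, with $d\ge b$, the higher cohomology of $\sP(d)$ vanishes. There $\fN_d$ is open in a projective bundle with fiber $\PP(H^0(\sP(d)))$. Now apply Proposition~\ref{prop:stable} and Theorem~\ref{thm:etale}.
\end{proof}

Every Horrocks transform has $c_1=c_3=0$, so our method gives no other Chern classes. Topologically, by contrast, every triple satisfying the Schwarzenberger conditions occurs, see Opie~\cite{Op}.

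\begin{question}
In characteristic zero, does every indecomposable rank 3 bundle on $\PP^5$ have a twist with $c_1=c_3=0$?
\end{question}

\end{document}
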